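\documentclass[a4paper,leqno,11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\on}{\operatorname}
\newcommand{\mc}{\mathcal}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\vac}{|0\rangle}
\newcommand{\imag}{\mathrm{i}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Weight}{\mathbf{w}}
\newcommand{\G}{\mathbf{g}}
\newcommand{\eu}{\mathsf{eu}}
\newcommand{\wt}{\widetilde}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Co}[Th]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Th]{Remark}

\title[Modular characters and symplectic leaves]{Vertex algebras with modular characters are quasi-lisse}
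\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Arakawa and Kawasetsu, extending a theorem of Zhu, showed that the character of a vertex operator algebra satisfies a modular linear differential equation if its associated variety has finitely many symplectic leaves. We prove the converse for all simple, self-dual, finitely strongly generated vertex operator algebras of CFT-type. Both conditions are also equivalent to the existence of an asymptotic datum of weight zero, and to the finiteness of the set of conformal dimensions of simple positive energy modules. In particular, the graded dimension alone decides whether such an algebra is quasi-lisse. The main step is a theorem of Poisson geometry: an affine cone with a Poisson bracket of negative degree has finitely many symplectic leaves as soon as every leaf is stable under dilations. Its proof uses the birational geometry of foliations.
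\end{abstract}

\maketitle

\section{Introduction}

The character of a vertex operator algebra records only the dimensions of its weight spaces, whereas its associated variety is built from operator products. It has been known since the work of Zhu \cite{Zhu} that finiteness properties of the variety force the character to be modular. This principle underlies much of rational conformal field theory, the theory of admissible affine vertex algebras and their $W$-algebras, and the study of four-dimensional superconformal theories through vertex algebras \cite{BR}. In this article we show that it can be reversed.

\subsection{Associated varieties and asymptotic data}
Let $V=\bigoplus_{n\in\Z_{\ge0}}V_n$ be a finitely strongly generated vertex operator algebra of CFT-type, with conformal vector $\omega$ and central charge $c$. The quotient $R_V=V/V_{(-2)}V$ is a graded Poisson algebra with bracket of degree $-1$, and the {\em associated variety} of $V$ is $X_V=\on{Specm}R_V$ \cite{Ara}. One calls $V$ {\em lisse} if $X_V$ is a point, and {\em quasi-lisse} if $X_V$ has finitely many symplectic leaves \cite{AK}.

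Let $\chi_V(\tau)=\sum_n(\dim V_n)q^{n-c/24}$, with $q=e^{2\pi\imag\tau}$, be the character of $V$. By a {\em modular linear differential equation} we mean an equation
\[
\vartheta^nf+g_1\vartheta^{n-1}f+\dots+g_nf=0,
\]
where $\vartheta^j$ is the iterated Serre derivative starting in weight $0$, and $g_j$ is a holomorphic modular form of weight $2j$ for $\on{SL}_2(\Z)$. The character satisfies such an equation if $V$ is lisse \cite{Zhu}, and more generally if $V$ is quasi-lisse \cite{AK}.

Following Kac and Wakimoto \cite{KW} and Arakawa, van Ekeren and Moreau \cite{AEM}, we say that $V$ {\em admits an asymptotic datum} if there are real numbers $\A_V\ne0$, $\Weight_V$ and $\G_V$ with
\[
\chi_V(\tau)\sim\A_V(-\imag\tau)^{\Weight_V/2}e^{\frac{\pi\imag}{12\tau}\G_V}
\]
as $\tau$ tends to $0$ along the positive imaginary axis. In \cite{AEM} the associated variety and the asymptotic datum are used side by side to find collapsing levels of $W$-algebras, and quasi-lisse vertex algebras are shown to admit an asymptotic datum \cite[Proposition 2.6]{AEM}. The {\em asymptotic weight} $\Weight_V$ vanishes for all the admissible level examples computed there. It equals $1$ for the Heisenberg algebra and $3$ for the universal Virasoro algebra, neither of which is quasi-lisse.

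\subsection{Main results}
Our first theorem shows that this pattern is general.

\begin{Th}\label{Th:main}
Let $V$ be a simple, self-dual, finitely strongly generated vertex operator algebra of CFT-type. The following conditions are equivalent.
\begin{enumerate}
\item $V$ is quasi-lisse.
\item $\chi_V$ satisfies a modular linear differential equation.
\item $V$ admits an asymptotic datum with $\Weight_V=0$.
\item Only finitely many numbers occur as conformal dimensions of simple positive energy $V$-modules.
\end{enumerate}
If they hold, then $0<\A_V\le1$. The equivalence of {\rm(1)} and {\rm(4)} does not require self-duality.
\end{Th}

In (4), a positive energy module is a $\Z_{\ge0}$-gradable one; its graded pieces may be infinite-dimensional. The theorem applies at every non-critical level to the simple affine vertex algebra $L_k(\g)$, and to the simple $W$-algebras of even nilpotent elements with the Dynkin grading \cite[Proposition 4.2]{AEM}.

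Since condition (3) is numerical, it passes to large subalgebras.

\begin{Co}\label{Co:ext}
Let $V\subset W$ be a conformal embedding of vertex operator algebras, both as in Theorem \ref{Th:main}. Assume that $\chi_W(\tau)/\chi_V(\tau)=o(|\tau|^{-1/2})$ as $\tau\downarrow0$. Then $V$ is quasi-lisse if and only if $W$ is.
\end{Co}

This covers the finite extensions, in the sense of \cite{AEM}, whose summands have finite quantum dimension. Riesen \cite{Rie} recently proved descent of the quasi-lisse property when $V$ is the fixed point subalgebra of a finite group. The exponent $1/2$ is optimal, as the Heisenberg subalgebra of a rank one lattice vertex algebra shows.

The heart of the proof of Theorem \ref{Th:main} involves no vertex algebras. Let $R=\bigoplus_{n\ge0}R_n$ be a finitely generated reduced Poisson algebra with $R_0=\C$, and let $X=\on{Spec}R$. Write $H_a=\{a,\cdot\}$ for $a\in R$, and let $\eu$ be the Euler vector field. Consider the condition
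\begin{equation}\tag{T}\label{eq:T}
\text{for every $x\in X$ there is $a\in R$ such that $\eu(x)=H_a(x)$.}
\end{equation}
It says that every symplectic leaf of $X$, in the sense of \cite{BG}, is stable under $\C^*$.

\begin{Th}\label{Th:Poisson}
Assume that $\{R_m,R_n\}\subset R_{m+n-\ell}$ for some $\ell>0$. Then $X$ has finitely many symplectic leaves if and only if it satisfies \eqref{eq:T}.
\end{Th}

For the nilpotent cone of a semisimple Lie algebra, \eqref{eq:T} follows from the Jacobson--Morozov theorem, and one recovers the finiteness of the number of nilpotent orbits. In general the leaves are not known beforehand to be algebraic, and nothing is assumed about the singularities of $X$.

\subsection{Earlier work and strategy}
The closest earlier work is that of Dong, Gao, Ren and Zhu \cite{DGRZ}. They attach a simple M\"obius vertex algebra $\mc{A}_p$ to each point $p\in X_V$, and prove that $X_V$ satisfies \eqref{eq:T} if the class of $\omega$ in the Zhu algebra is algebraic. Their idea is that a failure of \eqref{eq:T} at $p$ produces an oscillator in $\mc{A}_p$, which makes the character too small. Section \ref{sec:characters} follows this argument and rests on their construction. We arrange it so that it uses no hypothesis on the Zhu algebra.

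The principal new ingredient is Theorem \ref{Th:Poisson}, which leads from \eqref{eq:T} to finiteness. Under \eqref{eq:T} the symplectic leaves descend to a foliation of $\on{Proj}R$ with negative canonical class. We adapt the argument by which Araujo and Druel \cite{AD} show that the leaves of an algebraically integrable Fano foliation cannot be log terminal, using the positivity theorems of \cite{CP,Dru}. It shows that the foliation has an open leaf unless the Liouville volume form acquires poles on a resolution. We then prove that the image of these poles is a Poisson subvariety, and exclude it by induction and a vanishing theorem.

\subsection{Related problems}
If $V$ is quasi-lisse, then $\omega$ is nilpotent in $R_V$ \cite{AK}; this nilpotency is central to \cite{BR}. We do not know whether it can be added to the list in Theorem \ref{Th:main}. We do not treat vertex superalgebras, and Corollary \ref{Co:ext} does not settle the dominance conjecture \cite[Conjecture 1.3]{AEM}. For finer modular properties of quasi-lisse vertex algebras see \cite{AEL}, and for the affine examples see \cite{ADS}.

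\subsection*{Plan of the article}
Section \ref{sec:cones} concerns weights of canonical forms on cones; its main result is Proposition \ref{Pro:poles}. Section \ref{sec:foliations} recalls what we need about foliations. Theorem \ref{Th:Poisson} is proved in Section \ref{sec:Poisson}. Section \ref{sec:characters} contains the character estimates, and Section \ref{sec:proof} completes the proofs of Theorem \ref{Th:main} and Corollary \ref{Co:ext}.

\section{Canonical forms on cones}\label{sec:cones}

A {\em cone} is a variety $Z=\on{Spec}R$, where $R$ is a finitely generated $\Z_{\ge0}$-graded domain with $R_0=\C$. We write $\m$ for the ideal of the vertex. For a resolution of singularities $\mu\colon\wt Z\to Z$, set
\[
\mc{K}(Z)=H^0(\wt Z,\omega_{\wt Z}).
\]
This space of rational forms of top degree does not depend on $\mu$, which we may take to be $\C^*$-equivariant. It is a nonzero finitely generated graded $R$-module. We denote its lowest weight by $\kappa(Z)$. For a point, $\kappa=0$.

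By Grauert--Riemenschneider vanishing, $H^i(\wt Z,\omega_{\wt Z})=0$ for $i>0$. Let $m=\dim Z$, and let $^\vee$ denote the graded dual, which reverses weights. Grothendieck duality and graded local duality give
\begin{gather}
H^i_\m(R\mu_*\mc{O}_{\wt Z})=0\quad(i\ne m),\qquad
H^m_\m(R\mu_*\mc{O}_{\wt Z})=\mc{K}(Z)^\vee,\label{eq:dual1}\\
H^i_\m(\mc{K}(Z))=H^{m-i}(\wt Z,\mc{O}_{\wt Z})^\vee.\label{eq:dual2}
\end{gather}

\subsection{Projective models}\label{sub:models}
Assume that $R_1$ contains an element $u\ne0$. Choose $N$ such that $\bigoplus_jR_{jN}$ is generated by $R_N$, and a projective resolution $P\to\on{Proj}R$. Let $L$ be $1/N$ times the pullback to $P$ of the divisor of $u^N$. It is a semiample and big $\Q$-divisor, and $\C(Z)=\C(P)(u)$.

If the support of $L$ has simple normal crossings, then $\on{Spec}_P\bigoplus_{j\ge0}\mc{O}_P(\lfloor jL\rfloor)u^j$ is proper and birational over $Z$, cf.\ \cite{Dem}. Its singularities are toric, hence rational. Therefore
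\begin{equation}\label{eq:nonneg}
H^i(\wt Z,\mc{O}_{\wt Z})\text{ has no negative weights.}
\end{equation}

Let $Q\subset P$ be a prime divisor, $L_Q$ its coefficient in $L$, and $e$ the denominator of $L_Q$. There is a $\C^*$-invariant divisorial valuation $v_Q$ of $\C(Z)$ with
\[
v_Q(fu^j)=e(\on{ord}_Qf+jL_Q),\qquad f\in\C(P).
\]
It is nonnegative on $R$, and its centre on $Z$ is the cone over the image of $Q$. A rational top form of weight $w$ on $Z$ can be written as $\xi=u^w\frac{du}{u}\wedge\sigma$, where $\sigma$ is a rational top form on $P$. The usual computation in toric coordinates gives its order along $v_Q$:
\begin{equation}\label{eq:order}
v_Q(\xi)+1=e(\on{ord}_Q\sigma+wL_Q+1).
\end{equation}

\subsection{Poles of a homogeneous form}
The proof of the next result combines a vanishing theorem of Nadel type with the splitting argument of Kov\'acs \cite{Kov}.

\begin{Pro}\label{Pro:poles}
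Let $F$ be a cone with $\C[F]_1\ne0$, and let $\eta\ne0$ be a rational top form of weight $w$ on $F$. Assume that $\mc{K}(F)=J\eta$ for a proper ideal $J\subset\C[F]$. If $W$ is an irreducible component of maximal dimension of the zero set of $J$, then $\kappa(W)\ge w$.
\end{Pro}

\begin{proof}
Let $m=\dim W$, so that $m<\dim F$. Let $\mu\colon\wt F\to F$ and $\nu\colon\wt W\to W$ be equivariant resolutions. Consider the maps
\begin{equation}\label{eq:chain}
H^m_\m(\C[F])\to H^m_\m(\C[F]/J)\to H^m_\m(\C[W])\to H^m_\m(R\nu_*\mc{O}_{\wt W})=\mc{K}(W)^\vee.
\end{equation}
By \eqref{eq:dual2} and \eqref{eq:nonneg}, the weights of $H^{m+1}_\m(J)$ are at most $-w$. So the first map is surjective in weights $>-w$. The second is surjective because the kernel of $\C[F]/J\to\C[W]$ has support of dimension at most $m$. The third is dual to the inclusion of $\mc{K}(W)$ in the dualising module of $W$, so it is surjective too.

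We claim that the composite \eqref{eq:chain} is zero. Choose a closed subvariety of $\wt F\times_F\wt W$ which is generically finite and surjective over $\wt W$, and let $W'$ be a resolution of it. Write $f\colon W'\to\wt W$ for the projection, which is proper. The trace splits $\mc{O}_{\wt W}\to Rf_*\mc{O}_{W'}$, so the map
\[
H^m_\m(R\nu_*\mc{O}_{\wt W})\to H^m_\m(R(\nu f)_*\mc{O}_{W'})
\]
is injective. Its composite with \eqref{eq:chain} factors through $H^m_\m(R\mu_*\mc{O}_{\wt F})$, because $W'\to F$ factors through $\wt F$. That group vanishes by \eqref{eq:dual1}, which proves the claim.

Hence $\mc{K}(W)^\vee$ vanishes in weights $>-w$, that is, $\kappa(W)\ge w$.
\end{proof}

\section{Foliations}\label{sec:foliations}

A {\em foliation} on a smooth projective variety $P$ is a saturated subsheaf $\mc{F}\subset T_P$ closed under the Lie bracket; we allow $\mc{F}=0$. Its canonical class is $K_{\mc{F}}=-c_1(\mc{F})$. We use the same letter for the induced foliation on any birational model. Three known facts are needed.

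\begin{enumerate}
\item[(F1)] There are a smooth projective variety $Y$, a dominant rational map $g\colon P\dashrightarrow Y$ with irreducible general fibre, and a foliation $\mc{E}$ on $Y$ with $\mc{F}=(dg)^{-1}\mc{E}$, such that no algebraic subvariety of positive dimension through a very general point of $Y$ is tangent to $\mc{E}$ \cite[Section 2.3]{LPT}.
\item[(F2)] If the canonical class of a foliation is not pseudoeffective, then a general point lies on a rational curve tangent to the foliation (\cite[Theorem 1.1]{CP}, together with \cite{BDPP}).
\item[(F3)] Let $g\colon P\to Y$ be a surjective morphism of smooth projective varieties with connected fibres, and let $\mc{G}$ be the foliation by its fibres. Let $\Delta$ be an effective $\Q$-divisor with $(P,\Delta)$ log canonical. If $K_{P_y}+\Delta|_{P_y}$ is $\Q$-linearly equivalent to an effective divisor for very general $y$, then $K_{\mc{G}}+\Delta$ is pseudoeffective (\cite[Theorem 3.4]{CP}, \cite[Section 4]{Dru}).
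\end{enumerate}

They combine in a standard way.

\begin{Pro}\label{Pro:positivity}
Assume that the map $g$ of {\rm(F1)} is a morphism, and let $\Delta$ satisfy the hypotheses of {\rm(F3)}. Then $K_{\mc{F}}+\Delta$ is pseudoeffective.
\end{Pro}

\begin{proof}
By (F3) it suffices to show that $K_{\mc{F}}-K_{\mc{G}}$ is pseudoeffective. By flattening \cite[Lemma 7.3]{Vie}, there is a smooth birational model $g'\colon P'\to Y'$ of $g$, with a morphism $P'\to P$ which contracts every divisor whose image in $Y'$ has codimension at least two. By (F1) and (F2), the class $K_{\mc{E}}$ on $Y'$ is pseudoeffective.

Outside codimension two in $Y'$ the sheaf $\mc{E}$ is a subbundle, and there $dg'$ induces a generically bijective map $\mc{F}/\mc{G}\to g'^*\mc{E}$. Taking determinants, we see that $K_{\mc{F}}-K_{\mc{G}}-g'^*K_{\mc{E}}$ is effective up to divisors contracted in $P$. Now push forward to $P$.
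\end{proof}

\section{Poisson cones with conical leaves}\label{sec:Poisson}

We prove Theorem \ref{Th:Poisson} in the following form, which is suited to induction.

\begin{Th}\label{Th:induction}
Let $X=\on{Spec}R$ be a cone with a Poisson bracket of degree $-\ell<0$ which satisfies \eqref{eq:T}. Then the bracket is generically non-degenerate, and $\kappa(X)\le\frac{\ell}{2}\dim X$.
\end{Th}

\subsection{Set-up}
Every closed Poisson subvariety of $X$ is $\C^*$-stable and satisfies \eqref{eq:T}. By induction on the dimension we may assume that
\begin{equation}\label{eq:ind}
\text{Theorem \ref{Th:induction} holds for every proper irreducible closed Poisson subvariety of $X$.}
\end{equation}

Doubling the grading if necessary, we assume that $\ell\ge2$. Give $\C^4$ Darboux coordinates $u_1,u_2$ of weight $1$ and $v_1,v_2$ of weight $\ell-1$. The Poisson subvarieties of $X\times\C^4$ are the products $Z\times\C^4$ with $Z\subset X$ Poisson, and $\kappa(Z\times\C^4)=\kappa(Z)+2\ell$. So $X\times\C^4$ again satisfies \eqref{eq:T} and \eqref{eq:ind}, and it suffices to prove the conclusion for it. We replace $X$ by $X\times\C^4$. What we gain is that $\C^*$ acts freely outside the subset $\{u_1=u_2=0\}$, which has codimension two.

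Let $\Pi$ be the Poisson bivector and $2d$ its generic rank. Recall that $\Pi$ is regular on the normalisation of $X$ \cite{Kal}. By \eqref{eq:T}, the foliation of $X$ by generic symplectic leaves is the preimage of a foliation $\mc{F}$ of rank $2d-1$ on a resolution of $\on{Proj}R$. Let $Y$ and $\mc{E}$ be attached to $\mc{F}$ by (F1). We must show in particular that $Y$ is a point.

Let $Y^\circ\subset Y$ be a dense affine open set on which $\mc{E}$ is a subbundle with trivial determinant. We shall shrink $Y^\circ$ finitely many times. Let $X'$ be the normalisation of the closure in $X\times Y^\circ$ of the graph of $X\dashrightarrow Y$. It is an affine variety with a $\C^*$-action and with morphisms
\[
X\xleftarrow{\ \beta\ }X'\xrightarrow{\ h\ }Y^\circ,
\]
where $\beta$ is birational. A prime divisor on $X'$, or on a modification of $X'$, is {\em horizontal} if it dominates $Y^\circ$. From now on $y$ is a very general point of $Y^\circ$, and $F=h^{-1}(y)$. This is a normal cone, finite over its image in $X$, and $u_1$ is nonzero on it.

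\subsection{Hamiltonian vector fields}
Hamiltonian flows need not preserve the fibration $h$. They do, however, lift to $X'$.

\begin{Lem}\label{Lem:lift}
After shrinking $Y^\circ$, each $H_a$ with $a\in R$ is a regular vector field on $X'$.
\end{Lem}

\begin{proof}
Since $R$ is finitely generated and $X'$ is normal, it suffices to show that $H_a(f)$ has no pole along a horizontal prime divisor $D$, for $f\in\C[X']$. Choose a very general point $x$ of $D$ and put $y=h(x)$. Choose a holomorphic arc $\gamma(z)$ in $h^{-1}(y)$, transversal to $D$ at $\gamma(0)=x$. We must show that $H_a(f)\circ\gamma$ is holomorphic at $0$.

Let $\phi_s$ be the local holomorphic flow of $H_a$ on $X$. Define a holomorphic map from a small bidisc to $X$ by
\[
\Phi(z,s)=\phi_s(\beta(\gamma(z))).
\]
For small $z\ne0$ the arc lies in a generic symplectic leaf, and $\phi_s$ preserves this leaf. So the composite $\psi$ of $\Phi$ with $X\dashrightarrow Y$ is a meromorphic map, generically tangent to $\mc{E}$. It satisfies $\psi(z,0)=y$ for $z\ne0$.

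Suppose that the origin is a point of indeterminacy of $\psi$, and resolve it by blowing up points. The image of the exceptional fibre is a connected union of rational curves. It contains $y$, because the strict transform of $\{s=0\}$ is mapped to $y$. By continuity the resolved map is tangent to $\mc{E}$ over all of $Y^\circ$. We obtain a rational curve through $y$ tangent to $\mc{E}$, contrary to (F1).

Thus $\psi$ is holomorphic near the origin. The function $f\circ(\Phi,\psi)$ is meromorphic and integral over the ring of holomorphic germs, hence holomorphic. Its derivative in $s$ at $s=0$ is $H_a(f)\circ\gamma$.
\end{proof}

Let $\mu\colon\wt X\to X'$ be the functorial resolution. The $\C^*$-action and the vector fields $H_a$ lift to it \cite[Section 4]{GKK}. We shrink $Y^\circ$ so that $\wt X\to Y^\circ$ is smooth. The fibre $\wt F$ over $y$ is a resolution of $F$. Let $\mc{T}\subset T_{\wt X}$ be the preimage of $\mc{E}$. It is a subbundle of rank $2d$, containing the $H_a$ and the tangent spaces to the fibres.

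The second half of the next proof is the familiar restriction of canonical forms to members of a covering family, cf.\ \cite{HJ}.

\begin{Lem}\label{Lem:small}
Let $D\subset\wt X$ be a $\C^*$-stable horizontal prime divisor to which all the $H_a$ are tangent. Then $\kappa(W)<d\ell$ for every irreducible component $W$ of $\mu(D)\cap F$.
\end{Lem}

\begin{proof}
The closure $\Sigma$ of the image of $D$ in $X$ is a proper Poisson subvariety. By \eqref{eq:ind} it is generically symplectic, of dimension $2d_0\le2d$, and $\kappa(\Sigma)\le d_0\ell$.

If $d_0=d$, the $H_a$ would span $\mc{T}$ at a general point of $D$, so $\mc{T}$ would be tangent to $D$. This is impossible, since $\mc{T}$ contains the tangent spaces to the fibres and $D$ is horizontal. Hence $d_0<d$.

Choose $0\ne\xi\in\mc{K}(\Sigma)$ of weight $\kappa(\Sigma)$. Let $\widehat D$ be a resolution of $\mu(D)$ which maps to a resolution of $\Sigma$. Then $\xi$ pulls back to a regular $2d_0$-form on $\widehat D$. A component $\widehat W$ of the fibre of $\widehat D$ over $y$ is a resolution of $W$; let $m$ be its dimension. The conormal sequence gives a projection
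\[
\Omega^{2d_0}_{\widehat D}\big|_{\widehat W}\longrightarrow\omega_{\widehat W}\otimes{\textstyle\bigwedge^{2d_0-m}}T_y^*Y.
\]
At a general point of $\widehat W$ the map $\widehat D\to\Sigma$ is a submersion. Its restriction to $\widehat W$ is an immersion there, since $F$ is finite over its image in $X$. So the projection of $\xi$ is nonzero. As $\C^*$ acts trivially on $Y$, one of its components is a nonzero element of $\mc{K}(W)$ of weight $\kappa(\Sigma)<d\ell$.
\end{proof}

\subsection{Consequences of positivity}
Call a prime divisor on a birational model of $X$, or of $\on{Proj}R$, {\em contracted} if its image in $X$, respectively in $\on{Proj}R$, has codimension at least two.

\begin{Lem}\label{Lem:large}
{\ }
\begin{enumerate}
\item No horizontal prime divisor of $X'$ is contracted.
\item If $\dim Y>0$, then $\kappa(F)>d\ell$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $S\subset X$ be the union of $\{u_1=u_2=0\}$ and the closures of the images of the contracted divisors of $X'$. Choose a resolution $P\to\on{Proj}R$ such that $g\colon P\to Y$ is a morphism, the sum $B$ of the contracted prime divisors of $P$ has simple normal crossings, and $B$ contains the preimage of the projectivisation of $S$. Let $n=\dim P$, and define $L$ as in Section \ref{sub:models}, with $u=u_1$. Then $B\cdot L^{n-1}=0$, and the fractional part of $L$ is supported on $B$.

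Outside $B$ and a subset of codimension two, the normalisation of $X$ is a principal $\C^*$-bundle over $P$. On it, functions of weight $j$ are sections of $jL$, and $\eu$ trivialises the vertical tangent bundle. The polyvector $\Pi^d$ has weight $-d\ell$, so over this open set it is a nonzero section of $-K_{\mc{F}}-d\ell L$. Therefore
\begin{equation}\label{eq:Fano}
(K_{\mc{F}}+d\ell L)\cdot L^{n-1}\le0.
\end{equation}
The fibre $P_y$, with the restriction of $L$, is a model of the cone $F$ as in Section \ref{sub:models}.

(1) Suppose that $D'\subset X'$ is horizontal and contracted. Its strict transform in $\wt X$ is a component of the locus where $\wt X\to X$ has fibres of positive dimension. This locus is preserved by $\C^*$ and by the local flows of the $H_a$. By Lemma \ref{Lem:small}, a component $W$ of $D'\cap F$ satisfies $\kappa(W)<d\ell$.

Take an equivariant resolution $\widehat F$ of $F$ on which the strict transform $\widehat W$ of the divisor $W$ is smooth. Since $H^1(\widehat F,\omega_{\widehat F})=0$, the residue map
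\[
H^0(\widehat F,\omega_{\widehat F}(\widehat W))\to\mc{K}(W)
\]
is surjective. So its source has a nonzero element of weight $<d\ell$. Multiplying by a power of $u$, we obtain such an element $\xi=u^w\frac{du}{u}\wedge\sigma$ of weight $w=d\ell-1$.

For a prime divisor $Q\subset P_y$ we have $v_Q(\xi)\ge0$, unless $v_Q=\on{ord}_W$. In the latter case $v_Q(\xi)\ge-1$, and $Q\subset B$ by the choice of $S$. By \eqref{eq:order}, the divisor $\on{div}\sigma+(B+wL)|_{P_y}$ is effective. Apply Proposition \ref{Pro:positivity} to $\Delta=B+\Gamma$, where $\Gamma\sim_\Q wL$ is general. With \eqref{eq:Fano} we get
\[
0\le(K_{\mc{F}}+B+wL)\cdot L^{n-1}\le-L^n<0,
\]
a contradiction.

(2) Suppose that $\kappa(F)\le d\ell$. Then $\mc{K}(F)$ has a nonzero element of weight $w=d\ell$, and \eqref{eq:order} shows that $K_{P_y}+\lceil wL\rceil|_{P_y}$ is linearly equivalent to an effective divisor. As $L$ is big, we can write $L\sim_\Q g^*A+N$, with $A$ an ample $\Q$-divisor on $Y$ and $N$ effective. For small rational $\epsilon>0$ and general $\Gamma\sim_\Q(w-\epsilon)L$, put
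\[
\Delta=(\lceil wL\rceil-wL)+\epsilon N+\Gamma\ \sim_\Q\ \lceil wL\rceil-\epsilon g^*A.
\]
The pair $(P,\Delta)$ is Kawamata log terminal. Proposition \ref{Pro:positivity} and \eqref{eq:Fano} give
\[
0\le(K_{\mc{F}}+\Delta)\cdot L^{n-1}\le-\epsilon\,g^*A\cdot L^{n-1}.
\]
If $\dim Y>0$, then $g^*A$ is equivalent to an effective divisor with a component which is not contracted. The right-hand side is then negative, a contradiction.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{Th:induction}]
By Lemma \ref{Lem:large} (1), after shrinking $Y^\circ$ the map from $X'$ to the normalisation of $X$ is a local isomorphism at each point of codimension one. Hence $\Pi$ is regular on $X'$.

A trivialisation of $\det\mc{E}$ identifies $\det\mc{T}$ with $\det T_{\wt X/Y^\circ}$. The inverse of $\Pi^d$ thus becomes a rational section of $\omega_{\wt X/Y^\circ}$ of weight $d\ell$. Let $\eta$ be its restriction to $\wt F$. Since $\Pi^d$ is regular on the smooth locus of the normal variety $F$, we have $\mc{K}(F)=J\eta$ for an ideal $J\subset\C[F]$. The zero set of $J$ is the image of the polar divisor of $\eta$ on $\wt F$.

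Suppose that $J$ is proper, and let $W$ be a component of maximal dimension of its zero set. Then $W$ is a component of $\mu(D)\cap F$, where $D$ is a horizontal component of the divisor of zeros of $\Pi^d$ on $\wt X$. The local flows of the $H_a$ preserve $\Pi$, and $\C^*$ rescales it, so both preserve $D$. Lemma \ref{Lem:small} gives $\kappa(W)<d\ell$, whereas Proposition \ref{Pro:poles} gives $\kappa(W)\ge d\ell$.

This contradiction shows that $\eta\in\mc{K}(F)$, so $\kappa(F)\le d\ell$. By Lemma \ref{Lem:large} (2), $Y$ is a point. Hence $\dim X=2d$, the cone $F$ is the normalisation of $X$, and $\kappa(X)\le d\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:Poisson}]
The group $\C^*$ permutes the leaves. If there are finitely many, it preserves each of them, and \eqref{eq:T} holds.

Conversely, assume \eqref{eq:T} and argue by induction on $\dim X$. The irreducible components of $X$ are Poisson subvarieties, so we may assume that $X$ is irreducible. By Theorem \ref{Th:induction}, the smooth points at which the bracket is non-degenerate form a dense open set. This set is a single leaf. Its complement is a closed Poisson subvariety of smaller dimension which satisfies \eqref{eq:T}.
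\end{proof}

\begin{Rem}
It is not enough to assume \eqref{eq:T} at general points. On $\C^3$ with $\{h,x\}=x$, $\{h,y\}=y$ and $\{x,y\}=0$ there are infinitely many leaves, and \eqref{eq:T} fails only on the $h$-axis. The sign of the degree matters too. Let $S\to C$ be a smooth non-isotrivial family of projective curves over a projective curve. The cone over $S$ defined by the ample class $K_{S/C}$ has a bracket of degree $+1$, whose leaves are the vertex and the punctured cones over the fibres.
\end{Rem}

\section{Characters of M\"obius vertex algebras}\label{sec:characters}

By a {\em M\"obius vertex algebra} we mean a purely even graded vertex algebra $U=\bigoplus_{n\in\frac12\Z_{\ge0}}U_n$, with $U_0=\C\vac$ and $\dim U_n<\infty$, equipped with a compatible action of $\mathfrak{sl}_2=\langle L_{-1}=T,L_0,L_1\rangle$. It is {\em self-dual} if it has a non-degenerate invariant bilinear form. Invariance means that the adjoint of $Y(a,z)$ is
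\[
Y(e^{zL_1}(\imag/z)^{2L_0}a,1/z).
\]
A simple M\"obius vertex algebra with $L_1U_1=0$ is self-dual \cite{Li94,Roi}. We write $\Delta_a$ for the weight of $a$, and $\langle\cdots\rangle$ for vacuum correlation functions. We set
\[
Z_U(t)=\sum_n(\dim U_n)e^{-nt},\qquad\gamma_U=\limsup_{t\downarrow0}\,t\log Z_U(t).
\]
If $U$ is finitely strongly generated, then $\gamma_U<\infty$.

Let $U$ be self-dual, and let $Q_h=U_h\cap\ker L_1$. Then
\begin{equation}\label{eq:sl2}
U=\C\vac\oplus\bigoplus_{h>0,\ j\ge0}T^jQ_h.
\end{equation}
Two-point functions between $Q_h$ and $Q_{h'}$ vanish for $h\ne h'$. For $h=h'$ they are $z^{-2h}$ times a non-degenerate pairing. It follows that $(b,a)\mapsto\langle b(1)a(0)\rangle$ is non-degenerate on each $U_n$.

\subsection{An upper bound}
A bound of the following kind is also used in \cite{DGRZ}. We give a direct proof, modelled on the twisted modules for cyclic permutations \cite{BDM}.

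\begin{Pro}\label{Pro:bound}
Let $U$ be a self-dual M\"obius vertex algebra with $\gamma_U<\infty$. Then $Z_U(t)\le e^{\gamma_U/t}$ for all $t>0$.
\end{Pro}

\begin{proof}
We first show that, for all $k\ge1$ and all $n$,
\begin{equation}\label{eq:k-fold}
\dim(U^{\otimes k})_n\le2\dim U_{\le kn}.
\end{equation}
Put $a[z]=Y(e^{L_1/2z}a,z)$. Then $x^{L_0}a[z]x^{-L_0}=x^{\Delta_a}a[xz]$, and the adjoint of $a[z]$ is $(\imag/z)^{2\Delta_a}a[1/z]$. Let $\zeta=e^{2\pi\imag/k}$. Define linear maps $\Phi_m,\Psi_m\colon(U^{\otimes k})_n\to U_m$ on tensors $a=a_1\otimes\dots\otimes a_k$ of homogeneous vectors by
\begin{align*}
\prod_{j=1}^ka_j[\zeta^jx]\,\vac&=\sum_mx^{m-n}\Phi_m(a),\\
\prod_{j=1}^k(\imag\zeta^{-j})^{2\Delta_{a_j}}a_j[\zeta^{-j}x]\,\vac&=\sum_mx^{m-n}\Psi_m(a).
\end{align*}
Here each homogeneous component on the left is understood as the value of a rational function of the $k$ distinct points. For $b=b_1\otimes\dots\otimes b_k$, also of weight $n$, put
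\[
f_{b,a}(x)=\Big\langle\prod_jb_j[\zeta^j]\,\prod_ja_j[\zeta^jx]\Big\rangle,
\]
and extend this bilinearly. It is a rational function of $x$. Its poles in $\C^*$ lie at the $k$-th roots of unity, and each has order at most $2n$.

Suppose that $\Phi_m(a)=\Psi_m(a)=0$ for all $m\le kn$. Expanding for $|x|<1$, we see that $f_{b,a}$ vanishes at $0$ to order $>kn-n$. Replacing every field by its adjoint produces a factor $x^{-2n}$, and shows in the same way that $f_{b,a}$ vanishes at $\infty$ to order $>kn+n$. A nonzero rational function cannot have more zeros than poles, so $f_{b,a}=0$ for all $b$.

On the other hand, the operator product expansion gives
\[
\lim_{x\to1}(1-x)^{2n}f_{b,a}(x)=\langle(\theta b)(1)\,(\theta a)(0)\rangle,\qquad
\theta=\bigotimes_{j=1}^ke^{-2\pi\imag jL_0/k},
\]
where the right-hand side is computed in the self-dual algebra $U^{\otimes k}$. This pairing is non-degenerate, so $a=0$. This proves \eqref{eq:k-fold}.

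Summing \eqref{eq:k-fold} over $n\in\frac12\Z_{\ge0}$ gives
\[
Z_U(t)^k\le\frac{2}{1-e^{-t/2}}\,Z_U(t/k).
\]
Take $k$-th roots and let $k\to\infty$.
\end{proof}

\subsection{The vertex algebra at a point}
Let $V$ be as in Theorem \ref{Th:main}. We regard a point $p\in X_V$ as a linear form on $V$. For $i\ge1$ put
\[
E_i=\{a\in V\colon p(a_{(m)}V)=0\text{ for all }m<i-1\},
\]
so that $E_1=\ker p$. Let $\mc{G}^sV$ be the span of the vectors $a^1_{(m_1)}\cdots a^k_{(m_k)}\vac$ with $a^j\in E_{i_j}$ and $\sum_j(i_j/2-m_j-1)\ge s$. We use the following results.

\begin{Th}[{\cite[Theorems 4 and 3.5, Lemmas 3.1 and 3.4]{DGRZ}}]\label{Th:DGRZ}
{\ }
\begin{enumerate}
\item $T\mc{G}^sV\subset\mc{G}^{s+1}V$ and $(\mc{G}^sV)_{(m)}\mc{G}^{s'}V\subset\mc{G}^{s+s'-m-1}V$.
\item $\mc{A}_p=\bigoplus_s\mc{G}^sV/\mc{G}^{s+1/2}V$ is a simple M\"obius vertex algebra, and $L_1(\mc{A}_p)_1=0$.
\item The kernel of the natural map $E_2\to(\mc{A}_p)_1$ is $E_3+TE_1$.
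\item For $n\ge1$ the form $(a,b)\mapsto p(a_{(n-1)}b)$ on $V$ has finite rank $\rho_n(p)$, and
\[
\sum_s\dim(\mc{A}_p)_s\,x^{2s}=1+\frac{1-x}{1+x}\sum_{n\ge1}\rho_n(p)x^n.
\]
\end{enumerate}
\end{Th}

The next lemma is the comparison of characters made in \cite{DGRZ}, in the form we need.

\begin{Lem}\label{Lem:compare}
We have $Z_V(t)\le Z_{\mc{A}_p}(t)$ for all $t>0$, and $\gamma_{\mc{A}_p}=\gamma_V$.
\end{Lem}

\begin{proof}
The rank $\rho_n$ is lower semicontinuous and constant on $\C^*$-orbits, so $\rho_n(p)\ge\rho_n(0)$. By \eqref{eq:sl2},
\[
\rho_n(0)=\sum_{0<2h\le n}(n-2h+1)\dim Q_h.
\]
Theorem \ref{Th:DGRZ} (4) now gives $Z_{\mc{A}_p}(t)\ge Z_{\mc{A}_0}(t)=Z_V(t)$.

It remains to show that $\gamma_{\mc{A}_p}\le\gamma_V$. Let $a^1,\dots,a^r$ be homogeneous strong generators of weight at most $N$, and put $b^i=a^i-p(a^i)\vac\in E_1$. For $j\ge0$, the operator $b^i_{(-1-j)}$ raises the filtration degree by at least $j+\frac12$, and the weight by at most $j+N$. For any total order on these operators, the ordered monomials applied to $\vac$ span $V$ \cite{Li05}.

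Fix $K\ge1$, and choose an order which puts the operators with $j<K$ on the left. A monomial not in $\mc{G}^{s+1/2}V$ has at most $2s$ factors, and its factors with $j\ge K$ send $\vac$ into $V_{\le(1+N/K)s}$. Hence
\[
\dim(\mc{A}_p)_{\le s}\le(2s+1)^{rK}\dim V_{\le(1+N/K)s}.
\]
Put $t'=t/(1+2N/K)$. Since $\dim V_{\le m}\le e^{mt'}Z_V(t')$, we obtain
\[
Z_{\mc{A}_p}(t)\le Z_V(t')\sum_s(2s+1)^{rK}e^{-Nst'/K}.
\]
The sum is bounded by a polynomial in $1/t$. So $\gamma_{\mc{A}_p}\le(1+2N/K)\gamma_V$ for every $K$.
\end{proof}

\begin{Pro}\label{Pro:gap}
If $X_V$ does not satisfy \eqref{eq:T}, then $Z_V(t)e^{-\gamma_V/t}=O(t^{1/2})$ as $t\downarrow0$.
\end{Pro}

\begin{proof}
Suppose that \eqref{eq:T} fails at $p$, and write $\mc{A}=\mc{A}_p$. Since $p(TV)=0$, the vector $e=\omega-p(\omega)\vac$ lies in $E_2$. Let $x$ be its image in $\mc{A}_1$. As $e_{(0)}=T$ raises the filtration degree, we have $x_{(0)}=0$ on $\mc{A}$.

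If $x$ were zero, Theorem \ref{Th:DGRZ} (3) would give $b\in V$ with $e+Tb\in E_3$. Since $(e+Tb)_{(1)}=L_0-b_{(0)}$, we would have $p(L_0a)=p(b_{(0)}a)$ for all $a\in V$, which is \eqref{eq:T} at $p$. Hence $x\ne0$.

If $x_{(1)}x\ne0$, put $\mathfrak{h}=\C x$. Otherwise choose $x'\in\mc{A}_1$ with $x_{(1)}x'=\vac$, and put $\mathfrak{h}=\C x+\C x'$. By skew-symmetry all the zeroth products in $\mathfrak{h}$ vanish. So in both cases $\mathfrak{h}$ generates a non-degenerate Heisenberg algebra $M$, of rank $r\in\{1,2\}$, and
\[
\mc{A}=M\otimes\Omega,\qquad\Omega=\{a\in\mc{A}\colon\mathfrak{h}_{(n)}a=0\text{ for all }n>0\}.
\]
The space $\Omega$ is orthogonal to its complement $\sum_{n>0}\mathfrak{h}_{(-n)}\mc{A}$, so the invariant form is non-degenerate on it.

We claim that $\Omega$ is, as a graded space, a self-dual M\"obius vertex algebra $U$. Let $C$ be the commutant of $x$ in $\mc{A}$, which is an $\mathfrak{sl}_2$-stable subalgebra. If $r=1$, then $C=\Omega$ because $x_{(0)}=0$, and we take $U=C$. If $r=2$, then $C=\C[x_{(-1)},x_{(-2)},\dots]\otimes\Omega$ and $x$ is central in $C$. The ideal $I=\sum_{n>0}x_{(-n)}C$ is $\mathfrak{sl}_2$-stable and orthogonal to $C$, and we take $U=C/I$.

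Now $Z_{\mc{A}}=Z_MZ_U$, and $Z_M(t)\sim(t/2\pi)^{r/2}e^{r\pi^2/6t}$. By Lemma \ref{Lem:compare} we have $\gamma_U=\gamma_V-r\pi^2/6$. Proposition \ref{Pro:bound} applied to $U$ gives
\[
Z_V(t)\le Z_M(t)Z_U(t)\le Z_M(t)e^{\gamma_U/t}=O(t^{r/2}e^{\gamma_V/t}).\qedhere
\]
\end{proof}

\section{Characterisation of quasi-lisse vertex algebras}\label{sec:proof}

Theorem \ref{Th:Poisson}, applied to the reduced algebra of $R_V$, combines with Proposition \ref{Pro:gap} to give the following gap.

\begin{Th}\label{Th:gap}
Let $V$ be as in Theorem \ref{Th:main}. If $V$ is not quasi-lisse, then $Z_V(t)e^{-\gamma_V/t}=O(t^{1/2})$ as $t\downarrow0$.
\end{Th}

\begin{proof}[Proof of Theorem \ref{Th:main}]
We have $\chi_V(\imag t/2\pi)=e^{ct/24}Z_V(t)$. So condition (3) says that $Z_V(t)e^{-\gamma_V/t}$ tends to a nonzero limit $\A_V$, and then $\G_V=6\gamma_V/\pi^2$. In that case $0<\A_V\le1$ by Proposition \ref{Pro:bound}. The implication (3)$\Rightarrow$(1) is Theorem \ref{Th:gap}, and (1)$\Rightarrow$(2) is the main theorem of \cite{AK}.

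\smallskip

(2)$\Rightarrow$(3). The function $\chi_V(-1/\tau)$ solves the same equation, which has a regular singularity at $q=0$. It is therefore a finite sum of terms $\tau^jq^\lambda f(q)$, with $j\in\Z_{\ge0}$, $\lambda\in\C$, and $f$ holomorphic at $0$. Collecting the dominant terms, we get
\[
Z_V(1/s)=s^je^{\gamma s}(\phi(s)+o(1))\qquad(s\to+\infty),
\]
where $j\ge0$, $\gamma$ is real, and $\phi$ is a nonzero finite linear combination of functions $e^{\imag\nu s}$ with $\nu$ real. Since $\phi$ is almost periodic, it is nonnegative and does not tend to $0$. Hence $\gamma=\gamma_V$, and Proposition \ref{Pro:bound} forces $j=0$.

It remains to show that $\phi$ is constant. By the Cauchy--Schwarz inequality,
\[
Z_V\Big(\frac{t_++t_-}{2}\Big)^2\le Z_V(t_+)Z_V(t_-).
\]
Take $t_\pm=1/(s\pm a)$ with $a$ fixed; their mean is $1/(s-a^2/s)$. We find $\phi(s)^2\le\phi(s+a)\phi(s-a)+o(1)$, and by almost periodicity the error term can be dropped. Thus $2\phi(s)\le\phi(s+a)+\phi(s-a)$ for all real $s$ and $a$. A bounded convex function on the real line is constant.

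\smallskip

For the last two implications we do not assume self-duality. Let $\on{Zhu}(V)$ be the Zhu algebra. Its simple modules are the tops of the simple positive energy $V$-modules \cite{Zhu}. As $\on{Zhu}(V)$ has at most countable dimension, its Jacobson radical is nil, and the central element $[\omega]$ acts on each simple module by a scalar, the conformal dimension. So (4) holds if and only if $[\omega]$ is algebraic over $\C$.

\smallskip

(4)$\Rightarrow$(1). Theorem 1 of \cite{DGRZ} states that if $V$ is simple, finitely strongly generated and of CFT-type, and $[\omega]$ is algebraic, then for each $p\in X_V$ there is $b\in V$ with $p(L_0a)=p(b_{(0)}a)$ for all $a\in V$. This is \eqref{eq:T}, so Theorem \ref{Th:Poisson} applies.

\smallskip

(1)$\Rightarrow$(4). This is a standard argument. The graded algebra $\on{gr}\on{Zhu}(V)$ is a Poisson quotient of $R_V$, and symbols of central elements are killed by all the $H_a$. So it suffices to show that, in a finitely generated Poisson $R_V$-module, the space killed by all the $H_a$ is finite-dimensional.

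The associated primes of such a module are Poisson ideals. Hence it has a finite filtration by Poisson submodules, each of whose quotients is torsion-free over an irreducible Poisson subvariety of $X_V$. That subvariety has an open leaf, on which the quotient is a vector bundle. A section killed by all the $H_a$ is determined by its value at one point of the leaf, and the claim follows. Thus the centre of $\on{Zhu}(V)$ is finite-dimensional, and $[\omega]$ is algebraic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Co:ext}]
We have $Z_V\le Z_W=o(t^{-1/2})Z_V$, so $\gamma_V=\gamma_W$. Call this number $\gamma$. If $V$ is quasi-lisse, then $Z_W(t)e^{-\gamma/t}$ is bounded away from zero as $t\downarrow0$, by Theorem \ref{Th:main}. If $W$ is quasi-lisse, then for the same reason $t^{-1/2}Z_V(t)e^{-\gamma/t}\to\infty$. In either case Theorem \ref{Th:gap} shows that the other algebra is quasi-lisse.
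\end{proof}

\end{document}
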